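\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Hyp}{\mathbb H^2}
\newcommand{\Mass}{\mathbf M}
\numberwithin{equation}{section}

\title{A Fourier approach to L. C. Young's Doubling Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $K$ there is a smooth Jordan curve in some Euclidean space whose least spanning area is more than $K$ times that of the same curve traversed twice. Nonorientable surfaces are allowed as fillings of the single curve. Thus the constant in R.~Young's inequality for multiples of a cycle cannot be independent of the ambient dimension. We also show that this inequality, and its consequences for flat chains modulo $2$, fail in every infinite-dimensional Banach space. The lower bound comes from Fourier coefficients built from distance functions to the ideal boundary of the hyperbolic plane.
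\end{abstract}

\maketitle

\section{Introduction}

The \emph{least area} $a(\Gamma)$ of an integral $1$-cycle $\Gamma$ in $\R^N$ is the infimum of the masses of the integral $2$-currents with boundary $\Gamma$. We write $a_2(\Gamma)$ for the corresponding infimum over flat chains modulo $2$. Every compact surface spanning $\Gamma$, orientable or not, has area at least $a_2(\Gamma)$, and
\[
a_2(\Gamma)\le a(\Gamma),\qquad a(2\Gamma)\le 2a(\Gamma).
\]
In $\R^3$ the second inequality is an equality \cite{Fed74}. L.~C.~Young \cite{You63} discovered that it can be strict in $\R^4$, and Morgan \cite{Mor84} and White \cite{Whi84} found similar examples for higher multiples. This raises the problem of how small $a(2\Gamma)/a(\Gamma)$ can be. R.~Young \cite{You18} proved that
\begin{equation}\label{eq:young}
a(\Gamma)\le C_N\,a(2\Gamma)\qquad\text{for every integral $1$-cycle $\Gamma$ in }\R^N.
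\end{equation}
His proof uses uniform rectifiability, and the constant it produces depends on $N$. To our knowledge, it has remained open whether one constant works in all dimensions, and whether \eqref{eq:young} holds in Hilbert space.

In this paper, we answer both questions in the negative. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $K>0$ there are an integer $N$ and a smooth Jordan curve $\Gamma\subset\R^N$ such that
\[
a(\Gamma)\ge a_2(\Gamma)>K\,a(2\Gamma).
\]
\end{theorem}

Inequality \eqref{eq:young} and its analogues for cycles of higher dimension have two basic consequences in $\R^N$ \cite{You18}. An integral flat chain that vanishes modulo $2$ is twice an integral flat chain, and a cycle modulo $2$ of finite mass is the reduction of an integral cycle. Both statements make sense for the currents of Ambrosio and Kirchheim \cite{AK00} in a Banach space; see \cite{AKa11,AW11}. In that setting, an \emph{integral flat chain} is a sum $P+\partial W$, where $P$ and $W$ are integer rectifiable currents of finite mass. It \emph{vanishes modulo $2$} if it is a limit, in the flat norm, of doubles of integral flat chains.

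\begin{theorem}\label{thm:banach}
Let $E$ be an infinite-dimensional Banach space. Then $a(\Gamma)/a(2\Gamma)$ is unbounded over the integral $1$-cycles in $E$. Moreover, $E$ contains an integer rectifiable $2$-current $S$, of finite mass and compact support, such that $\partial S$ vanishes modulo $2$ but is not twice an integral flat chain. In particular, no integral cycle has the same multiplicities as $S$ modulo $2$.
\end{theorem}

Together with \eqref{eq:young}, this shows that a Banach space satisfies an inequality $a(\Gamma)\le C\,a(2\Gamma)$ if and only if it is finite-dimensional.

The proof of Theorem \ref{thm:main} starts from a closed hyperbolic surface $Y$, tiled by $n$ hexagons, with injectivity radius at least $L$. We arrange that every cut making $Y$ orientable has length at least $cn$. We also map $Y$ into $\R^N$ so that, up to the scale $L$, points at distance $d$ are sent at least about $\sqrt d$ apart. If $\Gamma$ is the image of a cut along the sides of the tiling, then $2\Gamma$ bounds the image of $Y$, which has area at most $Cn$. To estimate a filling of $\Gamma$, we extend the distance functions from the ideal boundary of $\Hyp$ to a large neighborhood of the image of $Y$. The first Fourier modes of their exponentials define a projection back to $Y$, whose local Lipschitz constant at distance $t$ is at most $C(1+t)$. The slice of a filling at distance $t$ projects to a cycle homologous to the cut modulo $2$. Integration in $t$ then gives $a_2(\Gamma)\ge cn\log L$.

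The Fourier form of our projection is suggested by the work of Chen, Li, and Zhong \cite{CLZ26} on Gromov's filling area conjecture. They pass from boundary-distance functions to their Fourier coefficients, bound the derivatives of the resulting maps pointwise, and use homology with coefficients in $\Z_2$ to force the images to be large. For them, the last step removes an orientability assumption. For us, working modulo $2$ is indispensable, because a bound obtained from a calibration doubles when the curve is doubled. We use only the modes $0$ and $\pm1$, and we exponentiate first in order to make them equivariant. The resulting projection is a version of the barycenter maps of Besson, Courtois, and Gallot \cite{BCG95} and of Burago and Ivanov \cite{BI13}. Estimating a filling by slicing neighborhoods of its boundary goes back to Gromov \cite{Gro83}.

The use of a cut in a nonorientable surface is L.~C.~Young's original idea; his surface is a Klein bottle. If the ambient Riemannian metric may be chosen freely, integral and real minima can differ by any factor; see Liu \cite{Liu23}. The difficulty here is that the ambient space is flat. Our map into Euclidean space adapts the homology covers by which Arzhantseva, Guentner, and \v Spakula \cite{AGS12} embedded graphs of large girth coarsely in Hilbert space. We use covers of odd exponent, as in Khukhro \cite{Khu14}, so that nonorientability survives. The base surface is obtained by the reflection group trick \cite{Dav08}, with a finite group that has no short coset cycles. Such groups were constructed in much greater generality by Otto \cite{Ott12}, and we give a direct argument for the case we need.

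We do not treat odd multiples of a curve. We also do not address the question of whether $a(\Gamma)\le C_N\,a(\nu\Gamma)/\nu$ holds in a fixed dimension, uniformly in $\nu$.

The rest of the paper has three parts. Section \ref{sec:fourier} constructs the Fourier projection and proves the area estimate for any surface with three stated properties. Section \ref{sec:surfaces} constructs surfaces with these properties. Section \ref{sec:proofs} deduces the two theorems.

\subsection*{AI Disclosure} This paper was written by an AI system. The proofs have not been formally verified.

\section{Busemann Functions and the Fourier Projection}\label{sec:fourier}

Let $Y$ be a closed hyperbolic surface, possibly disconnected, tiled side to side by $n$ regular right-angled hexagons. Orient the hexagons arbitrarily, and let $S_Y$ be their sum. Every side occurs twice in $\partial S_Y$, so that
\[
\partial S_Y=2T
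\]
for an integral cellular cycle $T$. Let $E$ be a Banach space, and let $C_0\ge1$. We call a map $\Phi:Y\to E$ an \emph{$L$-model with constant $C_0$} if the following conditions hold.
\begin{enumerate}
\item[(M1)] The injectivity radius of $Y$ is at least $L$.
\item[(M2)] The map $\Phi$ is $C_0$-Lipschitz, and for all $y,y'\in Y$,
\[
\min\{d_Y(y,y'),L\}\le C_0\left(\|\Phi(y)-\Phi(y')\|^2+1\right).
\]
\item[(M3)] Every rectifiable $1$-cycle modulo $2$ in $Y$ that is homologous to $T$ modulo $2$ has length at least $n/C_0$.
\end{enumerate}
In this section we fix such a model. The positive constants $c$ and $C$ depend only on $C_0$, and $L$ is assumed to be large in terms of $C_0$.

\subsection{The first Fourier modes}

Write $[x,y]=x_0y_0-x_1y_1-x_2y_2$ for $x,y\in\R^3$, and realize $\Hyp$ as the sheet $\{[x,x]=1,\ x_0>0\}$. For $\theta\in\mathbb S^1=\R/2\pi\Z$, set
\[
\ell_\theta:=(1,\cos\theta,\sin\theta),\qquad b_\theta(x):=\log[x,\ell_\theta].
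\]
Thus $b_\theta$ is the Busemann function, or renormalized distance, from the boundary point $\theta$. It is $1$-Lipschitz, and the two ends of the geodesic through $x$ and $x'$ give
\begin{equation}\label{eq:osc}
\max_\theta\left(b_\theta(x)-b_\theta(x')\right)-\min_\theta\left(b_\theta(x)-b_\theta(x')\right)=2d(x,x').
\end{equation}

For a continuous function $u:\theta\mapsto u_\theta$ on $\mathbb S^1$, define
\[
V(u):=\int_0^{2\pi}e^{-2u_\theta}\,(1,\cos\theta,\sin\theta)\,d\theta,
\qquad
\beta(u):=\frac{V(u)}{\sqrt{[V(u),V(u)]}}.
\]
Since the weight $e^{-2u}$ is positive, $V(u)$ lies in the interior of the future cone. Hence $\beta(u)\in\Hyp$.

An isometry $g$ of $\Hyp$, possibly orientation reversing, acts linearly on $\R^3$. Write $g\ell_\theta=\mu(\theta)\ell_{\psi(\theta)}$ with $\mu>0$, and define $gu$ by
\[
(gu)_{\psi(\theta)}:=u_\theta-\log\mu(\theta).
\]
With this convention, the function $b(x):\theta\mapsto b_\theta(x)$ satisfies $b(gx)=gb(x)$.

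\begin{lemma}\label{lem:beta}
For all continuous $u,u'$, every isometry $g$, and every $x\in\Hyp$,
\[
\beta(gu)=g\beta(u),\qquad \beta(b(x))=x,\qquad d(\beta(u),\beta(u'))\le2\|u-u'\|_\infty.
\]
\end{lemma}

\begin{proof}
Differentiating $g\ell_\theta=\mu\ell_\psi$ and taking Lorentz norms gives $|\psi'|=1/\mu$. Therefore,
\[
V(gu)=\int_0^{2\pi}e^{-2u_\theta}\mu^2\,\ell_{\psi(\theta)}\,|\psi'|\,d\theta
=\int_0^{2\pi}e^{-2u_\theta}\,g\ell_\theta\,d\theta=gV(u).
\]
This proves the first identity. The second holds at $x=(1,0,0)$, where $b(x)=0$, and hence everywhere.

Let $\varepsilon=\|u-u'\|_\infty$. Since $[\ell_\theta,\ell_\varphi]\ge0$, we have
\[
e^{-2\varepsilon}\le\frac{[V(u),\ell_\varphi]}{[V(u'),\ell_\varphi]}\le e^{2\varepsilon}
\]
for every $\varphi$. The logarithm of this quotient differs from $b_\varphi(\beta(u))-b_\varphi(\beta(u'))$ by a constant. The last assertion now follows from \eqref{eq:osc}.
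\end{proof}

\subsection{Extended distance functions and the area estimate}

Define $R$ by
\[
C_0\left((4R+4)^2+1\right)=\frac L4,
\]
so that $c\sqrt L\le R\le\sqrt L$. Set
\[
\rho(z):=\operatorname{dist}(z,\Phi(Y)),\qquad U:=\{z\in E:\rho(z)<R\}.
\]
For $z\in U$, consider the nonempty compact set
\[
B(z):=\{y\in Y:\|z-\Phi(y)\|\le2R+2\}.
\]
By (M2), its diameter is at most $L/4$. By (M1), it has an isometric lift $y\mapsto\tilde y$ to the universal cover $\Hyp$ of the component that contains it. We extend the Busemann functions by
\begin{equation}\label{eq:extension}
u_\theta(z):=\min_{y\in B(z)}\left(b_\theta(\tilde y)+4C_0\|z-\Phi(y)\|^2\right).
\end{equation}
This is a continuous function of $\theta$. Changing the lift by a deck transformation $g$ replaces $u(z)$ by $gu(z)$. By Lemma \ref{lem:beta}, the image of $\beta(u(z))$ in $Y$ does not depend on the lift. We denote it by $F(z)$, and call $F:U\to Y$ the \emph{Fourier projection}.

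\begin{lemma}\label{lem:projection}
If $z,z'\in U$ and $\|z-z'\|\le1$, then
\begin{equation}\label{eq:lipschitz}
d_Y(F(z),F(z'))\le C(1+\rho(z))\|z-z'\|.
\end{equation}
Moreover, $F\circ\Phi$ is homotopic to the identity of $Y$.
\end{lemma}

\begin{proof}
Let $y$ attain the minimum in \eqref{eq:extension}, and put $s=\|z-\Phi(y)\|$ and $t=\rho(z)$. Choose $y_0$ with $\|z-\Phi(y_0)\|=t$. Comparing $y$ with $y_0$ and using (M2), we find
\[
4C_0s^2\le4C_0t^2+d_Y(y,y_0)\le4C_0t^2+C_0(2s^2+2t^2+1).
\]
Thus $2s^2\le6t^2+1$, and $s\le2t+1$.

In particular, $y\in B(z')$. Since $B(z)$ and $B(z')$ intersect, their union lies in a ball of radius $L/4$, and we lift them together. With $\delta=\|z-z'\|$, we obtain
\[
u_\theta(z')-u_\theta(z)\le4C_0\left((s+\delta)^2-s^2\right)\le4C_0(4\rho(z)+3)\delta.
\]
The same holds with $z$ and $z'$ exchanged, and $\rho(z')\le\rho(z)+1$. Lemma \ref{lem:beta} gives \eqref{eq:lipschitz}.

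Now let $z=\Phi(y_0)$. Taking $y=y_0$ in \eqref{eq:extension} shows that $u_\theta(z)\le b_\theta(\tilde y_0)$. For every $y\in B(z)$, condition (M2) gives
\[
b_\theta(\tilde y)\ge b_\theta(\tilde y_0)-C_0\left(\|z-\Phi(y)\|^2+1\right),
\]
so that $u_\theta(z)\ge b_\theta(\tilde y_0)-C_0$. By Lemma \ref{lem:beta}, $d_Y(F(\Phi(y_0)),y_0)\le2C_0<L$. Shortest geodesics therefore provide the homotopy.
\end{proof}

We can now bound the area of a filling of $\Phi_\#T$. Only the part of the filling that lies in $U$ is used.

\begin{proposition}\label{prop:area}
Let $\Sigma$ be an integer rectifiable $2$-current of finite mass in $E$ or, if $E=\R^N$, a flat $2$-chain modulo $2$ of finite mass. Suppose that $\partial\Sigma$ agrees with $\Phi_\#T$ in $U$, modulo $2$ in the second case. Then
\[
\|\Sigma\|(U)\ge cn\log L.
\]
\end{proposition}

\begin{proof}
The boundary of $\Sigma$ has finite mass in $U$, so we may slice $\Sigma$ there by the $1$-Lipschitz function $\rho$; see \cite[4.2.1 and 4.2.26]{Fed69} and \cite[Section 5]{AK00}. For almost every $t\in(0,R)$, the restriction of $\Sigma$ to $\{\rho<t\}$ has boundary $\Phi_\#T+Z_t$, where $Z_t$ is a rectifiable cycle supported in $\{\rho=t\}$. Moreover,
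\[
\int_0^R\Mass(Z_t)\,dt\le\|\Sigma\|(U).
\]
Push this restriction forward by $F$ and reduce modulo $2$. Since $F\circ\Phi$ is homotopic to the identity, $F_\#Z_t$ is homologous to $T$ modulo $2$. By (M3) and \eqref{eq:lipschitz},
\[
\frac n{C_0}\le\Mass(F_\#Z_t)\le C(1+t)\,\Mass(Z_t).
\]
Consequently,
\[
\|\Sigma\|(U)\ge cn\int_0^R\frac{dt}{1+t}=cn\log(1+R).
\]
Since $R\ge c\sqrt L$, the proposition follows.
\end{proof}

\section{Surfaces That Are Far from Orientable}\label{sec:surfaces}

In this section, we construct models whose constant does not depend on $L$.

\begin{proposition}\label{prop:models}
There is an absolute constant $C_0$ such that, for every sufficiently large integer $L$, there is an $L$-model $\Phi:Y\to\R^N$ with constant $C_0$. Moreover, $\Phi_\#T$ is a polyhedral cycle, and $\Phi(Y)$ has diameter at most $C_0\sqrt n$.
\end{proposition}

We first choose a nonorientable triangulated surface $X$ with a spectral gap. We then remove neighborhoods of its vertices and close it up by reflections. This gives a hyperbolic surface $Y_0$ whose walls are recorded by two graphs of large girth. Finally, $Y$ is the cover of $Y_0$ induced by the $\Z_3$-homology covers of these graphs. Throughout the construction,
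\[
M:=4(L+1)^2.
\]

\subsection{A modular triangulation}

The vertices of the Farey triangulation are the primitive vectors of $\Z^2$ up to sign. Its triangles are the sets $\{v,w,v+w\}$ with $\det(v,w)=\pm1$, and its dual graph is a trivalent tree. Let $p\equiv1\pmod4$ be a prime. The same definition, applied to the nonzero vectors of $\F_p^2$ up to sign, gives the quotient $X^+$ of the Farey triangulation by the principal congruence subgroup of level $p$. This is a closed connected triangulated surface. It is oriented by declaring $(v,w,v+w)$ to be positive when $\det(v,w)=1$.

Choose $\iota\in\F_p$ with $\iota^2=-1$. Multiplication by $\iota$ is a simplicial involution of $X^+$ that reverses the orientation. The vertices $v$ and $\iota v$ are distinct, are not adjacent, and have no common neighbor. Hence the quotient $X$ is a simplicial surface with orientation double cover $X^+$. Its vertices are the nonzero vectors up to powers of $\iota$, and two of them are adjacent exactly when $\det(v,w)^4=1$.

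Let $J$ be the vertex set of $X$. We regard edges $e$ and triangles $g$ as subsets of $J$. Let $G$ be the trivalent graph dual to $X$. A \emph{patch} is the image in $X$ of a union of at most $M$ Farey triangles that is connected in the dual tree. The triangles visited by any walk of length less than $M$ in $G$ form a patch.

\begin{lemma}\label{lem:patch}
If $p$ is sufficiently large in terms of $M$, then every patch $\tau$ is an isomorphic image of a triangulated ideal polygon. Moreover, every simplex of $X$ whose vertices lie in $\tau$ belongs to $\tau$.
\end{lemma}

\begin{proof}
Up to $SL_2(\Z)$, there are finitely many unions $\tilde\tau$ of the stated kind. Each is a convex ideal polygon, and so contains every Farey simplex spanned by its vertices. The determinant of two distinct vertices of $\tilde\tau$ is a nonzero integer of absolute value at most some $D=D(M)$. If $p>D^4$, this integer is nonzero modulo $p$, and its fourth power is $1$ modulo $p$ only if it equals $\pm1$. Thus distinct vertices of $\tilde\tau$ remain distinct in $X$, and no new adjacencies appear among them.
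\end{proof}

We fix such a prime $p$. Orient the triangles of $X$ arbitrarily. For an edge $e$, put $\sigma_e=1$ if the two triangles at $e$ are coherently oriented, and $\sigma_e=-1$ otherwise. We use the same notation for the edges of any cover of $G$.

We need one deep fact. It follows from Selberg's theorem \cite{Sel65} that the graphs $G^+$ dual to $X^+$ form an expander family; see \cite[Section 4.4]{Lub94}. That is, there is an absolute constant $\lambda>0$ such that
\begin{equation}\label{eq:selberg}
\sum_{\text{edges }xx'}|f(x)-f(x')|^2\ge\lambda\sum_x|f(x)|^2
\end{equation}
for every function $f$ of mean zero on the vertices of $G^+$.

\begin{lemma}\label{lem:gap}
Let $\widehat G\to G$ be a principal covering, possibly disconnected, whose group is $\Z_3^r$ for some $r$. Then every complex function $f$ on the vertices of $\widehat G$ satisfies
\[
\sum_{e=xx'}|f(x)-\sigma_ef(x')|^2\ge\frac\lambda9\sum_x|f(x)|^2.
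\]
\end{lemma}

\begin{proof}
A function $f$ on $G$ defines a function on $G^+$, equal to $f(g)$ on the lift of $g$ with the chosen orientation and to $-f(g)$ on the other lift. This function has mean zero, so \eqref{eq:selberg} gives
\begin{equation}\label{eq:signed}
\sum_{e=gg'}|f(g)-\sigma_ef(g')|^2\ge\lambda\sum_g|f(g)|^2.
\end{equation}

On $\widehat G$, expand $f$ in the characters of $\Z_3^r$ along each fiber. By Parseval's identity, it suffices to prove that
\[
\sum_{e=gg'}|f(g)-\sigma_e\chi_ef(g')|^2\ge\frac\lambda9\sum_g|f(g)|^2
\]
for functions $f$ on $G$ and arbitrary cube roots of unity $\chi_e$. The map $\kappa(se^{i\varphi})=se^{3i\varphi}$ is $3$-Lipschitz on $\C$ and preserves absolute values. It also satisfies $\kappa(\sigma_e\chi_ew)=\sigma_e\kappa(w)$. Applying \eqref{eq:signed} to $\kappa\circ f$ proves the claim.
\end{proof}

\subsection{The reflection construction}

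Let $W$ be the free product of groups of order two with generators $s_j$, $j\in J$. For $I\subset J$, let $W_I$ be the subgroup generated by the $s_j$ with $j\in I$. Let $r_I:W\to W_I$ be the retraction that kills the other generators. We use the subscript $I$ in the same way for quotients of $W$, and we let a patch stand for its vertex set.

Since $W$ is residually finite, it has a finite quotient in which no nontrivial element of length at most $M$ becomes trivial. Let $A$ be the quotient of $W$ by the intersection of the kernels of all homomorphisms into this finite group. Then $A$ is finite, and every $r_I$ descends to $A$. It follows that
\begin{equation}\label{eq:short-words}
\text{if $w\in W$ has length at most $M/2$ and its image lies in $A_I$, then $w\in W_I$.}
\end{equation}
Indeed, $w^{-1}r_I(w)$ has length at most $M$ and is trivial in $A$.

To a finite quotient $H$ of $W$ that surjects onto $A$, we associate two graphs. The first, $G_1$, is the Cayley graph of $H$, with one edge for each pair $\{h,hs_j\}$. The second, $G_2$, has vertices $(hH_g,g)$ and edges $(hH_e,e)$. If $g$ and $g'$ are the two triangles at $e$, then the edge $(hH_e,e)$ joins $(hH_g,g)$ to $(hH_{g'},g')$.

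\begin{lemma}\label{lem:girth}
The group $H$ can be chosen so that $G_1$ and $G_2$ have girth at least $M$.
\end{lemma}

\begin{proof}
For $G_1$, this follows from the choice of $A$.

Let $\tau$ be a patch. The groups $A_g$ and $A_e$, indexed by its triangles and its interior edges, form a finite tree of finite groups. Its fundamental group $\Pi_\tau$ is virtually free, and it acts properly and cocompactly on the Bass--Serre tree \cite{Ser80}. By residual finiteness, $\Pi_\tau$ has a normal subgroup of finite index whose nontrivial elements move every vertex of this tree by more than $M$. Let $Q_\tau$ be the quotient group. The groups $A_g$, for $g$ in $\tau$, inject into $Q_\tau$. The quotient of the tree is the graph with vertex sets $Q_\tau/A_g$ and edge sets $Q_\tau/A_e$, and its girth exceeds $M$.

The triangles of $\tau$ containing a given vertex $j$ form a connected fan. Hence $s_j$ has a well-defined image in $Q_\tau$. Sending all other generators to $1$, we obtain a homomorphism $\pi_\tau:W\to Q_\tau$.

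For every triangle $g$ of $X$, the restriction of $\pi_\tau$ to $W_g$ factors through $A_g$. To see this, let $I$ be the set of vertices of $g$ that lie in $\tau$. By Lemma \ref{lem:patch}, $I$ is contained in a triangle $g'$ of $\tau$. The restriction is therefore the composition
\[
W_g\longrightarrow A_g\xrightarrow{\ r_I\ }A_I\subset A_{g'}\longrightarrow Q_\tau.
\]

Let $H$ be the image of $W$ in $A\times\prod_\tau Q_\tau$. By the preceding paragraph, the maps $H_g\to A_g$ are isomorphisms, and they take $H_e$ onto $A_e$. Consequently, $\pi_\tau$ induces a locally injective map from the part of $G_2$ above the dual tree of $\tau$ to the coset graph of $Q_\tau$. A cycle of length less than $M$ in $G_2$ lies above the dual tree of some patch. Its image would be a closed walk without backtracking in a graph of girth greater than $M$, which is impossible.
\end{proof}

We now build $Y_0$. For every $h\in H$ and every triangle $g$ of $X$, take a regular right-angled hyperbolic hexagon $(h,g)$. We regard it as the triangle $g$ with its corners cut off, and orient it as $g$. Its sides alternate between \emph{vertex sides}, labeled by the vertices $j\in g$, and \emph{edge sides}, labeled by the edges $e\subset g$. Its corners are labeled by the pairs $(j,e)$ with $j\in e$.

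Glue side $j$ of $(h,g)$ to side $j$ of $(hs_j,g)$. Glue side $e$ of $(h,g)$ to side $e$ of $(h,g')$, where $g'$ is the other triangle at $e$. In both cases, match corners with equal labels. Exactly four hexagons,
\begin{equation}\label{eq:corner}
(h,g),\quad(h,g'),\quad(hs_j,g'),\quad(hs_j,g),
\end{equation}
meet at each corner. The result is a closed connected hyperbolic surface $Y_0$.

In the universal cover, the sides line up into complete geodesics, called \emph{walls}, and all sides on a wall have the same label. A \emph{gallery} is a walk from hexagon to hexagon across sides. The tiling of $\Hyp$ is generated by reflections, so a shortest gallery between two of its hexagons crosses no wall twice \cite{Dav08}. We call the image of such a gallery in $Y_0$ \emph{reduced}. Gallery distance and hyperbolic distance are comparable, up to absolute multiplicative and additive constants.

Define
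\[
q_1(h,g):=h\in G_1,\qquad q_2(h,g):=(hH_g,g)\in G_2.
\]
Crossing a vertex side moves $q_1$ along an edge and fixes $q_2$. Crossing an edge side moves $q_2$ along an edge and fixes $q_1$. Thus a gallery projects to a walk in $G_1$ and a walk in $G_2$, and their lengths add up to its own.

\begin{lemma}\label{lem:reduced}
The two projections of a reduced gallery of length at most $M/2$ are embedded paths. Consequently, the injectivity radius of $Y_0$ is at least $L$ when $L$ is large.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:girth}, it suffices to exclude backtracking.

Suppose that the walk in $G_1$ backtracks. Then the gallery enters some $(h,g)$ through a side $j$, crosses only edge sides until it reaches some $(h,g')$, and leaves through the side $j$. The intermediate triangles form a patch, in which both $g$ and $g'$ belong to the fan at $j$. After immediate reversals are canceled, the intermediate walk stays in this fan. Its lift to $\Hyp$ therefore runs alongside a single wall labeled $j$. This wall is crossed twice, a contradiction.

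Suppose that the walk in $G_2$ backtracks. Then the gallery enters some $(h,g)$ through a side $e$, crosses vertex sides spelling an element $w\in W_g$ whose image lies in $H_e$, and leaves through the side $e$. By \eqref{eq:short-words}, $w\in W_e$. After immediate reversals are canceled, the intermediate walk crosses only sides labeled by the two vertices of $e$. Its lift runs alongside a single wall labeled $e$, which is again a contradiction.

A nontrivial deck transformation of $Y_0$ takes each hexagon of $\Hyp$ to a different one. A shortest gallery between the two projects to closed walks in $G_1$ and $G_2$, so its length exceeds $M/2=2(L+1)^2$. This proves the second assertion.
\end{proof}

The next lemma shows that $q_1$ and $q_2$ together separate distant hexagons.

\begin{lemma}\label{lem:separate}
Let $x$ and $x'$ be hexagons of $Y_0$. If $q_i(x)$ and $q_i(x')$ are at distance at most $L$ in $G_i$ for both $i=1,2$, then $x$ and $x'$ are joined by a reduced gallery of length at most $L^2+2L$.
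\end{lemma}

\begin{proof}
Write $x=(h,g)$ and $x'=(h',g')$. A shortest path in $G_2$ lies above a patch $\tau$ with at most $L+1$ triangles, including $g$ and $g'$. Following the cosets along this path shows that $h^{-1}h'\in H_\tau$. A shortest path in $G_1$ represents $h^{-1}h'$ by a reduced word $s_{j_1}\cdots s_{j_k}$ with $k\le L$. By \eqref{eq:short-words}, every $j_i$ is a vertex of $\tau$.

Starting at $x$, cross edge sides within $\tau$ to reach a triangle containing $j_1$, and cross the side $j_1$. Repeat this for $j_2,\ldots,j_k$, and finally walk within $\tau$ to $g'$. This gallery ends at $x'$ and has length at most $k+(k+1)L\le L^2+2L$. We lift it to $\Hyp$ and replace it by a shortest gallery with the same ends.
\end{proof}

\subsection{The homology cover and its Euclidean image}

Orient the edges of $G_1\sqcup G_2$ and number them $1,\ldots,m$. A $1$-chain with coefficients in $\Z_3$ is then a vector $\xi\in\Z_3^m$. Fix a hexagon $x_0$ of $Y_0$. The hexagons of $Y$ are the pairs $(x,\xi)$, where $x$ is a hexagon of $Y_0$ and
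\[
\partial\xi=q_1(x)-q_1(x_0)+q_2(x)-q_2(x_0).
\]
When a side is crossed, $x$ changes as in $Y_0$, and the oriented edge traversed in $G_1\sqcup G_2$ is added to $\xi$. Around a corner \eqref{eq:corner}, one edge of each graph is traversed once in each direction, because $s_j\in H_e$. Hence $Y\to Y_0$ is an unbranched principal covering. Its group is the group of $1$-cycles of $G_1\sqcup G_2$ with coefficients in $\Z_3$. Let $n$ be the number of hexagons of $Y$.

At the center of the hexagon $(x,\xi)$, define
\begin{equation}\label{eq:embedding}
\Phi:=\left(e^{2\pi i\xi_1/3},\ldots,e^{2\pi i\xi_m/3}\right)\in\C^m=\R^{2m}.
\end{equation}
At a corner or at the midpoint of a side, let $\Phi$ be the average of its values at the adjacent centers. Extend $\Phi$ affinely over the barycentric subdivision, using a fixed bi-Lipschitz identification of its triangles with a Euclidean one.

\begin{proof}[Proof of Proposition \ref{prop:models}]
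Condition (M1) follows from Lemma \ref{lem:reduced}, since $Y$ covers $Y_0$.

We next verify (M2). If $\xi'-\xi$ has $k$ nonzero entries, then the values \eqref{eq:embedding} at $(x,\xi)$ and $(x',\xi')$ are at distance $\sqrt{3k}$. For adjacent hexagons $k=1$, so $\Phi$ is Lipschitz with an absolute constant.

Suppose that $k\le L$. The part of $\xi'-\xi$ in $G_i$ has boundary $q_i(x')-q_i(x)$. These two vertices are therefore equal or joined by a path in its support. By Lemma \ref{lem:separate}, there is a reduced gallery from $x$ to $x'$ of some length $l\le L^2+2L$. By Lemma \ref{lem:reduced}, its projections form a chain $\eta$ with exactly $l$ nonzero entries. Now $\xi'-\xi-\eta$ is a cycle supported on fewer than $M$ edges, so it vanishes by Lemma \ref{lem:girth}. Thus $l=k$, and the gallery lifts to a gallery from $(x,\xi)$ to $(x',\xi')$.

It follows that, in all cases, $k$ is at least the minimum of $L$ and the gallery distance in $Y$. This proves the lower bound in (M2) for centers of hexagons. Every point lies within a bounded distance of a center, so the bound holds in general after $C_0$ is increased.

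We now verify (M3). Modulo $2$, the cycle $T$ consists of the sides along which the two adjacent hexagons are not coherently oriented. Reversing the orientations of a set of hexagons changes $T$ by the boundary of that set. Hence every cellular cycle $T'$ homologous to $T$ modulo $2$ is the set of incoherent sides for some choice of orientations.

Record this choice by a function $f$ with values $\pm1$, relative to the orientations inherited from $X$. The graph whose vertices are the hexagons of $Y$ and whose edges are the edge sides is a disjoint union, over $h\in H$, of coverings of $G$ as in Lemma \ref{lem:gap}. An edge side $e$ between two hexagons $x$ and $x'$ belongs to $T'$ exactly when $f(x)\ne\sigma_ef(x')$, and it then contributes $4$ to the sum in that lemma. Therefore, $T'$ has at least $\lambda n/36$ sides.

By the deformation theorem, every rectifiable $1$-cycle modulo $2$ in $Y$ is homologous to a cellular cycle that is at most $C$ times as long. The constant $C$ is absolute because all the hexagons are congruent. This proves (M3).

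Finally, $\Phi_\#T$ is polyhedral by construction. Every edge of $G_1\sqcup G_2$ comes from a side of $Y_0$, so $m\le3n$. Since $\Phi(Y)$ lies in the ball of radius $\sqrt m$, the diameter bound follows.
\end{proof}

\section{The Least Area of a Doubled Curve}\label{sec:proofs}

Let $\Phi:Y\to E$ be an $L$-model with constant $C_0$, and put $\Gamma_L=\Phi_\#T$. Each hexagon has area $\pi$, and $\Phi$ is $C_0$-Lipschitz. Consequently,
\begin{equation}\label{eq:upper}
\partial(\Phi_\#S_Y)=2\Gamma_L,\qquad a(2\Gamma_L)\le\Mass(\Phi_\#S_Y)\le\pi C_0^2n.
\end{equation}
Both theorems follow by comparing this bound with Proposition \ref{prop:area}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the model given by Proposition \ref{prop:models}. By Proposition \ref{prop:area},
\[
a_2(\Gamma_L)\ge cn\log L
\]
with an absolute constant $c$. Together with \eqref{eq:upper}, this gives $a_2(\Gamma_L)>K\,a(2\Gamma_L)$ once $L$ is large enough.

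It remains to replace $\Gamma_L$ by a Jordan curve. The cycle $\Gamma_L$ is a finite sum of closed polygons. Joining them by segments traversed once in each direction, we obtain a single closed polygon that represents the same current. Since $N\ge3$, this polygon is a uniform limit of smooth Jordan curves $\Gamma$ of bounded length. The areas of the straight-line homotopies tend to zero, so $a(\Gamma-\Gamma_L)\to0$. Hence
\[
a_2(\Gamma)\to a_2(\Gamma_L),\qquad a(2\Gamma)\to a(2\Gamma_L),
\]
and the strict inequality persists for $\Gamma$ sufficiently far along the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}]
By Dvoretzky's theorem \cite{Dvo61}, for every $N$ there is a linear map $\Lambda:\R^N\to E$ with $|v|\le\|\Lambda v\|\le2|v|$. Composing with $\Lambda$ turns the models of Proposition \ref{prop:models} into models in $E$ with constant $2C_0$. Proposition \ref{prop:area} and \eqref{eq:upper} then show that $a(\Gamma_L)/a(2\Gamma_L)\to\infty$.

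For $k\ge1$, choose such a model with $\log L_k\ge2^k$, and let $n_k$ be its number of hexagons. Its surface contains an embedded disk of radius $L_k$, so $n_k\ge L_k^2$. Since $R\le\sqrt{L_k}$, the corresponding neighborhood $U$ has diameter at most $C\sqrt{n_k}$. Dilate by the factor $(2^kn_k)^{-1/2}$. We obtain an open set $U_k$, an integral current $S_k$ with compact support in $U_k$, and an integral cycle $\Gamma_k$ such that
\[
\partial S_k=2\Gamma_k,\qquad\Mass(S_k)\le C2^{-k},\qquad\operatorname{diam}U_k\le C2^{-k/2}.
\]
The diameters are summable. After translations along a line, we may therefore assume that the sets $U_k$ have disjoint closures and converge to a point outside all of them.

Set $S=\sum_kS_k$. This is an integer rectifiable current of finite mass and compact support. The partial sums converge in mass, and their boundaries are doubles of integral cycles. Hence $\partial S$ vanishes modulo $2$.

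Suppose that $\partial S=2(P+\partial\Sigma)$, where $P$ and $\Sigma$ are integer rectifiable currents of finite mass. Then $\partial P=0$. By the isoperimetric inequality in Banach spaces \cite{Wen05}, every integral $1$-cycle in $E$ bounds an integral current. We may thus assume that $P=0$. Then $\partial\Sigma$ agrees with $\Gamma_k$ in $U_k$, and Proposition \ref{prop:area} gives, after scaling,
\[
\|\Sigma\|(U_k)\ge c\,2^{-k}\log L_k\ge c
\]
for every $k$. The sets $U_k$ are disjoint, so $\Sigma$ has infinite mass, a contradiction.

Finally, an integral cycle with the same multiplicities as $S$ modulo $2$ would have the form $S-2\Sigma$, with $\Sigma$ integer rectifiable and of finite mass. This would give $\partial S=2\partial\Sigma$, which has just been excluded.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} shows that the best constants $C_N$ in \eqref{eq:young} tend to infinity. Because we use residual finiteness, the dimensions in our examples are enormous, and the argument gives no useful rate. We do not know the order of growth of $C_N$, or the least $N$ for which some curve in $\R^N$ satisfies $a(2\Gamma)<a(\Gamma)$.
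\end{remark}

\end{document}
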